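\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper, centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\pscal#1#2{\left\langle#1,\,#2\right\rangle}
\def\dist{d_{\partial\Omega}}
\def\Dinf{\Delta_{\infty}}
\def\cl{c^{1,1/2}_{\rm loc}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Entire solutions of the infinity Laplace equation]{Rigidity of entire classical solutions of the infinity Laplace equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^2$ solution of the infinity Laplace equation in $\R^n$ is affine, with no assumption on its growth. This was known in the plane, by Aronsson, and for solutions of class $C^4$, by Evans. The result holds more generally for viscosity solutions whose gradient is locally H\"older continuous with exponent larger than $1/2$. For such solutions we also obtain, with constants independent of the dimension, a Harnack inequality for the gradient and an interior $C^{1,1/2}$ estimate. The exponent $1/2$ in this estimate is optimal even among real analytic solutions.
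\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$, and consider the infinity Laplace equation in the whole space:
\begin{equation}\label{f:entire}
\Dinf u:=\pscal{\nabla^2u\,\nabla u}{\nabla u}=0\qquad\text{in }\R^n .
\end{equation}
The purpose of this paper is to determine all its classical solutions.

The question goes back to Aronsson, who introduced the equation in \cite{Ar67}. He proved in \cite{Ar68} that, for $n=2$, a nonconstant $C^2$ solution has no critical points, and that every $C^2$ solution in the whole plane is affine. As in Bernstein's theorem for minimal graphs, no condition at infinity is needed. Some regularity is needed, because the function
\begin{equation}\label{f:aronsson}
|x_1|^{4/3}-|x_2|^{4/3},
\end{equation}
which is of class $C^{1,1/3}$, solves \eqref{f:entire} in the viscosity sense (see \cite{Ar84, Cr}).

Aronsson's arguments are two-dimensional. In arbitrary dimension, Evans \cite{Ev} differentiated the equation twice and obtained an interior bound for $\nabla\log|\nabla u|$ when $u$ is of class $C^4$. This bound gives a Harnack inequality for $|\nabla u|$, and it implies that $C^4$ solutions of \eqref{f:entire} are affine. Later Yu \cite{Yu} excluded critical points for nonconstant $C^2$ solutions in every dimension. His argument is qualitative, and it left open whether the Harnack inequality and the rigidity theorem hold for $C^2$ solutions when $n\geq3$. To our knowledge both questions have remained open. The usual regularizations do not help: they also approximate \eqref{f:aronsson}, for which Evans' bound is false.

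More is known under a growth restriction. Viscosity solutions of \eqref{f:entire} which are bounded below are constant \cite{CEG}. Those with at most linear growth are affine: this is due to Savin \cite{Sav} for $n=2$, and for $n\geq3$ it follows by scaling from the $C^{1,\alpha}$ estimate in the recent preprint \cite{OAI}. These theorems say nothing about solutions of unrestricted growth. In the plane, the fine structure of viscosity solutions has lately been studied by Brustad \cite{Br} and Xu \cite{Xu}. Our contribution concerns mainly the case $n\geq3$.

We follow the strategy devised by Crasta and Fragal\`a \cite{CFd, CF} for Serrin-type problems for the infinity Laplacian. They study a $P$-function along the gradient flow of the solution, and they use supremal convolutions to make up for the missing derivatives. Once the $P$-function is known to be constant, the equation reduces to a first order one and rigidity follows. In their setting, the values of the $P$-function on different flow lines are tied together by the overdetermined boundary condition.

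For \eqref{f:entire} the $P$-function is $|\nabla u|$, and there is no boundary. We tie the flow lines together by a maximum principle which compares the slope of $u$ along a chord with the value of the $P$-function at \emph{one} of its endpoints. In the proof, that endpoint is moved along its flow line, where the $P$-function is constant. Hence no second derivative of the $P$-function is ever needed. Estimating a curvature through a two-point function is an idea known from the curve shortening flow, see Huisken \cite{Hu} and Andrews--Bryan \cite{AB}.

Our results are the following.

\begin{itemize}
\item[--] Theorem \ref{t:B} states that, in every dimension, $C^2$ solutions of \eqref{f:entire} are affine. In fact it covers all viscosity solutions of class $C^{1,\alpha}_{\rm loc}$ with $\alpha>1/2$.

\smallskip
\item[--] Theorem \ref{t:H} proves, in the same class, the bound $|\nabla\log|\nabla u||\leq 17/\dist$ in any domain $\Omega$, and thus a Harnack inequality for the gradient. It extends both Evans' estimate and Yu's theorem.

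\smallskip
\item[--] Theorem \ref{t:R} identifies the optimal a priori regularity of classical solutions. They satisfy a dimension-free interior estimate in $C^{1,1/2}$, and no such estimate holds with a larger exponent.
\end{itemize}

We do not know whether Theorems \ref{t:B} and \ref{t:H} hold in $C^{1,\alpha}_{\rm loc}$ when $1/3<\alpha\leq 1/2$ and $n\geq 3$. By \eqref{f:aronsson}, they fail for $\alpha=1/3$.

Section \ref{secprel} recalls the few known facts that we use. Section \ref{secmain} contains the statements of the theorems and of three intermediate propositions, from which Theorems \ref{t:B} and \ref{t:H} are deduced. The propositions are proved in Section \ref{secapp}, and Theorem \ref{t:R} in Section \ref{secreg}.

\section{Preliminaries}\label{secprel}

Let $\Omega\subset\R^n$ be open. We write $\dist$ for the distance from $\partial\Omega$, and $B_r(x)$ for the open ball of center $x$ and radius $r$.

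For $u\in C(\Omega)$, the \emph{second order sub-jet} $J^{2,-}u(x)$ consists of the pairs $(p,X)\in\R^n\times\R^{n\times n}_{\rm sym}$ such that
\[
u(y)\geq u(x)+\pscal{p}{y-x}+\tfrac12\pscal{X(y-x)}{y-x}+o(|y-x|^2)\qquad\text{as }y\to x,
\]
and $J^{2,+}u(x):=-J^{2,-}(-u)(x)$. The function $u$ is \emph{infinity harmonic} if it is a viscosity solution of $\Dinf u=0$, that is, if for all $x\in\Omega$
\begin{equation}\label{f:visc}
\pscal{Xp}{p}\leq0\quad\forall (p,X)\in J^{2,-}u(x),\qquad
\pscal{Xp}{p}\geq0\quad\forall (p,X)\in J^{2,+}u(x).
\end{equation}
For $u\in C^2(\Omega)$ this is equivalent to the pointwise equation, see \cite{CIL}.

We use supremal and infimal convolutions with a flat kernel. If $\overline B_\e(x)\subset\Omega$, we put
\[
P^+_\e(x):=\frac1\e\Big(\max_{\overline B_\e(x)}u-u(x)\Big),\qquad
P^-_\e(x):=\frac1\e\Big(u(x)-\min_{\overline B_\e(x)}u\Big).
\]
If $u\in C^1(\Omega)$, then $P^\pm_\e\to|\nabla u|$ locally uniformly as $\e\to0$. Infinity harmonic functions satisfy the comparison with cones of Crandall, Evans and Gariepy \cite{CEG}, which we need in the form
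\begin{equation}\label{f:cones}
-P^-_\e(x)\,|z-x|\leq u(z)-u(x)\leq P^+_\e(x)\,|z-x|\qquad\forall z\in\overline B_\e(x).
\end{equation}
The next lemma is a well known consequence (see \cite{CEG, Cr}).

\begin{lemma}\label{l:slope}
Let $u\in C^1(\Omega)$ be infinity harmonic, and let $\overline B_\e(x)\subset\Omega$. Then:
\begin{itemize}
\item[(i)] $|\nabla u(x)|\leq P^\pm_\e(x)$;
\item[(ii)] if $\nabla u(x)\neq0$, and $x^+$, $x^-$ are a maximum and a minimum point of $u$ on $\overline B_\e(x)$, then
\[
|\nabla u(x^\pm)|\geq P^\pm_\e(x),\qquad x^\pm=x\pm\e\,\frac{\nabla u(x^\pm)}{|\nabla u(x^\pm)|}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Statement (i) follows by letting $z\to x$ in \eqref{f:cones}. In (ii) we have $P^+_\e(x)>0$. Hence \eqref{f:cones} forces $|x^+-x|=\e$, and its second inequality is an equality at $z=x^+$. So the outer radial derivative of $u$ at $x^+$ is at least $P^+_\e(x)$, while the tangential derivatives vanish. For $x^-$, replace $u$ by $-u$.
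\end{proof}

Finally, the \emph{subdifferential} $D^-f(y)$ of a continuous function $f$ is the set of $p\in\R^n$ such that $f(z)\geq f(y)+\pscal{p}{z-y}+o(|z-y|)$ as $z\to y$. We shall use the following criterion, see \cite[Chapter 1, Section 7]{CLSW}.

\begin{lemma}\label{l:lip}
Let $f$ be continuous on an open ball $B$. If $|p|\leq K$ for every $y\in B$ and every $p\in D^-f(y)$, then $f$ is $K$-Lipschitz on $B$.
\end{lemma}

\section{Results}\label{secmain}

\emph{From now on $\Omega$ is an open connected subset of $\R^n$, possibly unbounded.}

\begin{definition}
We denote by $\cl(\Omega)$ the space of functions $u\in C^1(\Omega)$ such that
\[
|\nabla u(x)-\nabla u(y)|=o\big(|x-y|^{1/2}\big)\qquad\text{as }|x-y|\to0,
\]
uniformly for $x,y$ in any compact subset of $\Omega$.
\end{definition}

This space contains $C^2(\Omega)$, as well as $C^{1,\alpha}_{\rm loc}(\Omega)$ for every $\alpha\in(1/2,1]$.

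\begin{theorem}\label{t:B}
Every infinity harmonic function $u\in\cl(\R^n)$ is affine. In particular, every $C^2$ solution of \eqref{f:entire} is affine.
\end{theorem}

\begin{theorem}\label{t:H}
Let $\Omega\neq\R^n$, and let $u\in\cl(\Omega)$ be infinity harmonic and nonconstant. Then $\nabla u$ never vanishes, $\log|\nabla u|$ is locally Lipschitz, and
\begin{equation}\label{f:loggrad}
\big|\nabla\log|\nabla u|\big|\leq\frac{17}{\dist}\qquad\text{a.e. in }\Omega.
\end{equation}
Moreover, whenever $|x-y|<\dist(y)$,
\begin{equation}\label{f:harnack}
\Big(1-\frac{|x-y|}{\dist(y)}\Big)^{17}\leq\frac{|\nabla u(x)|}{|\nabla u(y)|}\leq\Big(1-\frac{|x-y|}{\dist(y)}\Big)^{-17}.
\end{equation}
\end{theorem}

The third result concerns the whole gradient, and not only its length.

\begin{theorem}\label{t:R}
{\rm (i)} There is an absolute constant $C$ with the following property. If $\Omega\neq\R^n$ and $u\in\cl(\Omega)$ is infinity harmonic, then
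\[
|\nabla u(x)-\nabla u(y)|\leq C\,|\nabla u(y)|\Big(\frac{|x-y|}{\dist(y)}\Big)^{1/2}
\qquad\text{whenever }|x-y|\leq10^{-3}\dist(y).
\]

{\rm (ii)} For every $n\geq2$ there are real analytic infinity harmonic functions $u_k$ on a ball of $\R^n$, with uniformly bounded gradients, such that for every $\alpha>1/2$ the $C^{0,\alpha}$ seminorm of $\nabla u_k$ on the concentric ball of half the radius tends to $+\infty$.
\end{theorem}

\begin{remark}
By Lemma \ref{l:slope}(i) and Theorem \ref{t:R}(i), a locally uniform limit of classical solutions is of class $C^{1,1/2}_{\rm loc}$. Thus \eqref{f:aronsson} is not a uniform limit of classical solutions in any neighborhood of a point where $x_1x_2=0$.
\end{remark}

We now describe the steps leading to Theorems \ref{t:B} and \ref{t:H}. In the three propositions below, $u\in\cl(\Omega)$ is infinity harmonic.

\begin{definition}
The \emph{$P$-function} of $u$ is $P:=|\nabla u|$. On the open set $\{P>0\}$ we put $\nu:=\nabla u/P$. A \emph{conservative flow line} is a $C^1$ curve $\gamma$ in $\{P>0\}$, defined on an interval containing $0$ in its interior, such that $\dot\gamma=\nu(\gamma)$ and $P\circ\gamma$ is constant.
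\end{definition}

Along such a curve we have
\begin{equation}\label{f:linear}
u(\gamma(s))=u(\gamma(0))+s\,P(\gamma(0)).
\end{equation}
When $u\in C^2(\Omega)$, every solution of $\dot\gamma=\nu(\gamma)$ satisfies
\begin{equation}\label{f:formal}
\frac{d}{ds}P(\gamma)=\frac{\Dinf u}{P^2}(\gamma)=0,\qquad
\ddot\gamma=\frac{\nabla^2u\,\nu}{P}(\gamma)=\nabla\log P(\gamma).
\end{equation}
In the class $\cl$, the field $\nu$ need not be Lipschitz, and $P$ is not known in advance to be differentiable. The first two propositions recover as much of \eqref{f:formal} as we need.

\begin{proposition}\label{p:flow}
Let $\overline B_{3s_0}(\bar x)\subset\{P>0\}$. For every $x\in B_{s_0}(\bar x)$ there is a conservative flow line $\gamma\colon[-s_0,s_0]\to\Omega$ with $\gamma(0)=x$.
\end{proposition}

\begin{proposition}\label{p:curv}
Let $P(y)>0$ and $p\in D^-(\log P)(y)$. Then every conservative flow line with $\gamma(0)=y$ satisfies
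\[
\dot\gamma(s)=\nu(y)+s\,p+o(s)\qquad\text{as }s\to0.
\]
In particular $\pscal{p}{\nu(y)}=0$.
\end{proposition}

The third proposition is the core of the paper. By Lemma \ref{l:slope}(i), the largest slope of a chord issuing from $y$ is at least $P(y)$. We show that it exceeds $P(y)$ only by a second order term.

\begin{proposition}\label{p:chord}
If $B_{6\rho}(y)\subset\Omega$, then
\begin{equation}\label{f:chord}
|u(x)-u(y)|\leq P(y)\,\rho\,\artanh\frac{|x-y|}{\rho}\qquad\forall x\in B_\rho(y).
\end{equation}
\end{proposition}

For $C^2$ solutions, Propositions \ref{p:flow} and \ref{p:curv} reduce to \eqref{f:formal}. A reader interested only in that case may therefore skip Subsections \ref{ss:flow} and \ref{ss:curv}.

\begin{proof}[Proof of Theorem \ref{t:B}]
Letting $\rho\to+\infty$ in \eqref{f:chord}, we get
\begin{equation}\label{f:global}
|u(x)-u(y)|\leq P(y)\,|x-y|\qquad\forall x,y\in\R^n.
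\end{equation}
Given $y,y'\in\R^n$, Lemma \ref{l:slope}(i) and \eqref{f:global}, applied at $y'$, yield
\[
rP(y)\leq\max_{\overline B_r(y)}u-u(y)\leq u(y')-u(y)+P(y')\,\big(r+|y-y'|\big).
\]
Dividing by $r$ and letting $r\to+\infty$, we find $P(y)\leq P(y')$. So $P$ is a constant $L$, and $u$ is $L$-Lipschitz. We may assume $L>0$.

For every $r>0$, Lemma \ref{l:slope}(i) gives points $x^\pm\in\overline B_r(0)$ with $\pm(u(x^\pm)-u(0))\geq Lr$. Since $u$ is $L$-Lipschitz, $|x^\pm|=r$ and $u$ is affine on each segment $[0,x^\pm]$, with slope $\pm L$. Differentiating at $0$ shows that $x^\pm=\pm r\nu_0$, where $\nu_0:=\nu(0)$. Hence $u(s\nu_0)=u(0)+Ls$ for all $s\in\R$, and therefore
\[
Ls-L|x-s\nu_0|\leq u(x)-u(0)\leq Ls+L|x-s\nu_0|\qquad\forall x\in\R^n,\ \forall s\in\R.
\]
Letting $s\to+\infty$ on the left and $s\to-\infty$ on the right, we obtain $u(x)=u(0)+L\pscal{\nu_0}{x}$.
\end{proof}

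\begin{proof}[Proof of Theorem \ref{t:H}]
Let $P(y)>0$ and $p\in D^-(\log P)(y)$, and let $\gamma$ be a conservative flow line with $\gamma(0)=y$. Since $|\dot\gamma|=1$, Proposition \ref{p:curv} gives, as $s\to0^+$,
\[
|\gamma(s)-y|^2=\int_0^s\!\!\int_0^s\Big(1-\frac12|\dot\gamma(t)-\dot\gamma(t')|^2\Big)\,dt\,dt'
=s^2-\frac{|p|^2}{12}s^4+o(s^4).
\]
We insert $x=\gamma(s)$ and $\rho=\dist(y)/6$ in \eqref{f:chord}. By \eqref{f:linear},
\[
s\leq\rho\artanh\frac{|\gamma(s)-y|}{\rho}=s+\Big(\frac1{3\rho^2}-\frac{|p|^2}{24}\Big)s^3+o(s^3).
\]
Hence $|p|\leq\sqrt8/\rho<17/\dist(y)$. By Lemma \ref{l:lip}, $\log P$ is locally Lipschitz in $\{P>0\}$, and its Lipschitz constant on $B_\e(z)$ is at most $17/(\dist(z)-\e)$ for small $\e$. In particular \eqref{f:loggrad} holds a.e.\ in $\{P>0\}$.

Now let $P(y)>0$ and $|e|=1$. For $0\leq t<\dist(y)$, and as long as $P$ stays positive along the segment, we have
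\[
\Big|\frac{d}{dt}\log P(y+te)\Big|\leq\frac{17}{\dist(y)-t}\qquad\text{for a.e. }t.
\]
Integrating, we see that $P$ cannot vanish in $B_{\dist(y)}(y)$ and that \eqref{f:harnack} holds there. It follows that the nonempty open set $\{P>0\}$ is relatively closed in $\Omega$, so it equals $\Omega$.
\end{proof}

\section{Proofs of intermediate results}\label{secapp}

Note that, on compact subsets of $\{P>0\}$, the field $\nu$ satisfies $|\nu(x)-\nu(y)|=o(|x-y|^{1/2})$ uniformly, just as $\nabla u$ does.

\subsection{Proof of Proposition \ref{p:flow}}\label{ss:flow}
We use the discrete gradient flow of \cite{Cr}. The approximate $P$-function $P^+_\e$ is monotone along it, and we show that our regularity assumption makes it almost constant.

Let $\e$ be small. Put $x_0:=x$, and for $0\leq j\leq s_0/\e+2$ let $x_{j+1}$ be a maximum point of $u$ on $\overline B_\e(x_j)$. All the points considered below lie in $B_{3s_0}(\bar x)$, and all error terms are uniform in $j$. By Lemma \ref{l:slope},
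\begin{equation}\label{f:up}
x_{j+1}=x_j+\e\,\nu(x_{j+1}),\qquad P^+_\e(x_j)\leq P(x_{j+1})\leq P^+_\e(x_{j+1}).
\end{equation}

To obtain an opposite inequality, we take two steps backwards from $x_{j+2}$. Let $y_1$ be a minimum point of $u$ on $\overline B_\e(x_{j+2})$, and let $y_0$ be a minimum point of $u$ on $\overline B_\e(y_1)$. Since $x_{j+1}\in\overline B_\e(x_{j+2})$, Lemma \ref{l:slope} gives
\begin{equation}\label{f:down}
P^+_\e(x_{j+1})\leq P^-_\e(x_{j+2})\leq P(y_1)\leq P^-_\e(y_1)=\frac{u(y_1)-u(y_0)}{\e}.
\end{equation}
By the same lemma,
\[
h:=y_0-x_j=\e\,\big[\nu(x_{j+2})+\nu(x_{j+1})-\nu(y_1)-\nu(y_0)\big].
\]
The four points in the bracket belong to $\overline B_{2\e}(x_{j+2})$, so $|h|=o(\e^{3/2})$. Since $y_0-h=x_j$ and $y_1-h\in\overline B_\e(x_j)$, we obtain
\begin{align*}
u(y_1)-u(y_0)&=u(y_1-h)-u(x_j)+\int_0^1\pscal{\nabla u(y_1-th)-\nabla u(y_0-th)}{h}\,dt\\
&\leq\e\,P^+_\e(x_j)+o(\e^{1/2})\,o(\e^{3/2}).
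\end{align*}
Together with \eqref{f:up} and \eqref{f:down}, this shows that
\[
0\leq P^+_\e(x_{j+1})-P^+_\e(x_j)\leq o(\e).
\]
We add at most $s_0/\e+1$ of these inequalities and recall that $P^+_\e\to P$ locally uniformly. This gives $P(x_j)=P(x)+o(1)$ for $j\leq s_0/\e+1$.

Along a sequence $\e\to0$, the unit speed polygons with vertices $x_j$ converge uniformly on $[0,s_0]$ to a curve $\gamma$. By \eqref{f:up} and the continuity of $\nu$ we have $\dot\gamma=\nu(\gamma)$, and by the previous estimate $P\circ\gamma=P(x)$. The same construction applied to $-u$ defines $\gamma$ on $[-s_0,0]$. \qed

\subsection{Proof of Proposition \ref{p:curv}}\label{ss:curv}
Let $s\neq0$ be small, let $N$ be a unit vector, and put $z:=y+s^2N$. By Proposition \ref{p:flow} there is a conservative flow line $\eta$ with $\eta(0)=z$, defined on an interval independent of $s$ and $N$. We set
\[
D:=\eta-\gamma,\qquad \mu:=\max_{|t|\leq|s|}|D(t)|,\qquad
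\theta(s):=\max_{|t|\leq|s|}|\dot\gamma(t)-\dot\gamma(0)|.
\]
All error terms below refer to $s\to0$ and are uniform in $N$ and in $|t|\leq|s|$.

Clearly $\mu\leq s^2+2|s|$, so $|\dot D|=|\nu(\eta)-\nu(\gamma)|\leq o(1)\,\mu^{1/2}$. Integration gives $\mu\leq s^2+o(1)\,|s|\,\mu^{1/2}$. Therefore
\begin{equation}\label{f:close}
|D(t)|=O(s^2),\qquad|\dot D(t)|=o(|s|).
\end{equation}
Since $u\in\cl$ and $\nabla u(\gamma(t))=P(y)\dot\gamma(t)$, it follows that
\[
u(\eta(t))-u(\gamma(t))=P(y)\pscal{\dot\gamma(t)}{D(t)}+o(|s|^3).
\]
We subtract this identity at $t=0$ from the same identity at $t=s$. Using \eqref{f:linear} for both curves, we get
\begin{equation}\label{f:ident}
s\,\frac{P(z)-P(y)}{P(y)}=s^2\pscal{\dot\gamma(s)-\dot\gamma(0)}{N}+\int_0^s\big\langle\dot\gamma(s),\dot D(t)\big\rangle\,dt+o(|s|^3).
\end{equation}
As $\dot\gamma$ and $\dot\eta$ are unit vectors, $\langle\dot\gamma(t),\dot D(t)\rangle=-\frac12|\dot D(t)|^2$. Moreover $|\dot\gamma(s)-\dot\gamma(t)|\leq2\theta(s)$. Hence, by \eqref{f:close}, the integral in \eqref{f:ident} is $o(s^2)\,(|s|+\theta(s))$. On the other hand, since $p\in D^-(\log P)(y)$,
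\[
\frac{P(z)-P(y)}{s^2P(y)}\geq\pscal{p}{N}+o(1).
\]
Dividing \eqref{f:ident} by $s^3$, we conclude that
\[
\Big\langle p-\frac{\dot\gamma(s)-\dot\gamma(0)}{s},\,N\Big\rangle\leq o(1)\Big(1+\frac{\theta(s)}{|s|}\Big).
\]
The unit vector $N$ is arbitrary, so
\begin{equation}\label{f:almost}
\Big|\frac{\dot\gamma(s)-\dot\gamma(0)}{s}-p\Big|\leq o(1)\Big(1+\frac{\theta(s)}{|s|}\Big).
\end{equation}

For $s$ small and $0<|t|\leq|s|$, estimate \eqref{f:almost} at $t$ gives
\[
|\dot\gamma(t)-\dot\gamma(0)|\leq(|p|+1)|s|+\tfrac12\theta(s).
\]
Taking the maximum over $t$, we find $\theta(s)\leq2(|p|+1)|s|$. Thus the right-hand side of \eqref{f:almost} tends to zero, which is the claimed expansion. The orthogonality of $p$ and $\nu(y)$ follows from $|\dot\gamma|=1$. \qed

\subsection{Proof of Proposition \ref{p:chord}}\label{ss:chord}
We may assume that the ball is centered at the origin and, by continuity in $\rho$, that $\overline B_R(0)\subset\Omega$, where $R:=6\rho$. For $y\in B_R(0)$ let
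\[
r(y):=\frac{R^2-|y|^2}{6R}.
\]
Then $r(0)=\rho$, and
\begin{equation}\label{f:r}
0<r(y)\leq\min\Big\{\frac R6,\ \frac{R-|y|}{3}\Big\},\qquad|\nabla r|\leq\frac13,\qquad\nabla^2r=-\frac{1}{3R}\,I.
\end{equation}
For $\tau\in[0,1)$ put $\phi(\tau):=\artanh\tau$ and $\chi(\tau):=\tau\phi'(\tau)-\phi(\tau)$. Since $\phi$ is strictly convex, $\phi(\tau)\geq\tau$ and $\phi'(\tau)=(1-\tau^2)^{-1}$, we have
\begin{equation}\label{f:chi}
0<\chi(\tau)\leq\tau^3\phi'(\tau)\qquad\forall\tau\in(0,1).
\end{equation}
Fix $\delta>0$ and let $G:=\sqrt{P^2+\delta^2}$. On the open set
\[
\mathcal D:=\big\{(x,y):\ y\in B_R(0),\ |x-y|<r(y)\big\}\subset B_R(0)\times B_R(0)
\]
we define
\[
\psi(x,y):=r(y)\,\phi\Big(\frac{|x-y|}{r(y)}\Big),\qquad Z(x,y):=u(y)-u(x)-G(y)\,\psi(x,y).
\]
It suffices to prove that $Z\leq0$ in $\mathcal D$. Indeed, \eqref{f:chord} then follows by taking $y=0$, letting $\delta\to0$, and applying the result also to $-u$.

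Suppose that $m:=\sup_{\mathcal D}Z>0$. Along a sequence approaching $\partial\mathcal D$, up to a subsequence, either $r(y)\to0$ or $\psi\to+\infty$. In the first case $u(y)-u(x)\to0$, and in the second $Z\to-\infty$, because $G\geq\delta$. Hence $m$ is attained at some $(x,y)\in\mathcal D$. Moreover $x\neq y$, since $Z$ vanishes on the diagonal. In particular $\psi$ is smooth near $(x,y)$. We set
\[
\ell:=|y-x|,\qquad e:=\frac{y-x}{\ell},\qquad\tau:=\frac{\ell}{r(y)}\in(0,1).
\]
When no argument is shown, $\phi,\phi',\chi$ are evaluated at $\tau$, the functions $P,G,\nu,r$ at $y$, and $\psi$ at $(x,y)$. We have
\begin{equation}\label{f:zeta}
\nabla_x\psi=-\phi'e,\qquad\zeta:=\nabla_y\psi=\phi'e-\chi\nabla r,
\end{equation}
and $\zeta\neq0$ by \eqref{f:r} and \eqref{f:chi}.

\medskip
\emph{Step 1: first order conditions.}
Maximality with respect to the first variable gives
\begin{equation}\label{f:gradx}
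\nabla u(x)=G\phi'e\neq0.
\end{equation}
Maximality with respect to the second variable says that, for $z$ near $y$,
\[
G(z)\geq\widetilde G(z):=\frac{u(z)-u(x)-m}{\psi(x,z)},
\]
with equality at $z=y$. The function $\widetilde G$ is of class $C^1$, and
\[
\nabla\widetilde G(y)=\frac{\nabla u(y)-G\zeta}{\psi}.
\]

If $P(y)=0$, then $P(z)=o(|z-y|^{1/2})$, so that $G(z)=\delta+o(|z-y|)$. This forces $\nabla\widetilde G(y)=0$, hence $\zeta=0$, which is false. Therefore $P(y)>0$. Since $\log P=\frac12\log(G^2-\delta^2)$ is an increasing function of $G$, we obtain
\[
p:=\frac{G}{P^2\psi}\,(P\nu-G\zeta)\in D^-(\log P)(y).
\]
By Proposition \ref{p:curv}, $p$ is orthogonal to $\nu$. Denote by $\zeta^\perp$ the component of $\zeta$ orthogonal to $\nu$. Then $\pscal{\zeta}{\nu}=P/G$ and $p=-G^2\zeta^\perp/(P^2\psi)$. As $G\geq P$, we get
\begin{equation}\label{f:first}
0<\pscal{\zeta}{\nu}\leq1,\qquad\pscal{\zeta}{p}\leq-\frac{|\zeta^\perp|^2}{\psi}.
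\end{equation}

\medskip
\emph{Step 2: second order condition.}
Let $\gamma$ be a conservative flow line with $\gamma(0)=y$. By Proposition \ref{p:curv},
\[
\gamma(t)=y+t\nu+\frac{t^2}{2}\,p+o(t^2).
\]
Fix $a\in\R\setminus\{0\}$, and put $t(x'):=\pscal{x'-x}{e}/a$. The function $G$ is constant along $\gamma$, and $u\circ\gamma$ is affine by \eqref{f:linear}. So, for $x'$ near $x$, the inequality $Z(x',\gamma(t(x')))\leq m$ reads
\[
u(x')\geq\Phi(x'):=u(y)+P\,t(x')-G\,\psi\big(x',\gamma(t(x'))\big)-m,
\]
with equality at $x'=x$. The function $\Phi$ has a second order Taylor expansion at $x$. Its coefficients form an element of $J^{2,-}u(x)$, whose first component is $\nabla u(x)$. By \eqref{f:visc} and \eqref{f:gradx}, the second order coefficient of $t\mapsto\Phi(x+ate)$ at $t=0$ is nonpositive. This means that
\begin{equation}\label{f:second}
\frac{d^2}{dt^2}\,\psi(x+ate,\,y+t\nu)\Big|_{t=0}+\pscal{\zeta}{p}\geq0.
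\end{equation}
By continuity, \eqref{f:second} also holds for $a=0$.

Let $\vartheta\in[0,\pi]$ be the angle between $e$ and $\nu$. At $t=0$, the length $|y+t\nu-x-ate|$ has first derivative $\cos\vartheta-a$ and second derivative $\sin^2\vartheta/\ell$. The function $(\ell,r)\mapsto r\,\phi(\ell/r)$ has partial derivatives $\phi'$ and $-\chi$, and its Hessian is the quadratic form $(\dot\ell,\dot r)\mapsto\phi''\,(\dot\ell-\tau\dot r)^2/r$. We choose
\[
a:=\cos\vartheta-\tau\pscal{\nabla r}{\nu},
\]
so that this quadratic form gives no contribution. Then \eqref{f:r}, \eqref{f:first} and \eqref{f:second} yield
\[
\frac{\phi'\sin^2\vartheta}{\ell}+\frac{\chi}{3R}\geq\frac{|\zeta^\perp|^2}{\psi}.
\]
Multiplying by $r$ and using $r\leq R/6$, we arrive at
\begin{equation}\label{f:key}
\frac{\phi'\sin^2\vartheta}{\tau}+\frac{\chi}{18}\geq\frac{|\zeta^\perp|^2}{\phi}.
\end{equation}

\medskip
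\emph{Step 3: conclusion.}
By \eqref{f:r} and \eqref{f:zeta},
\[
|\zeta^\perp|^2\geq(\phi')^2\sin^2\vartheta-\tfrac23\,\chi\,\phi'\sin\vartheta.
\]
We insert this in \eqref{f:key} and multiply by $\tau\phi$. Recalling that $\tau\phi'-\phi=\chi$, we find
\[
\chi\,\phi'\sin^2\vartheta\leq\tfrac23\,\tau\,\chi\,\phi'\sin\vartheta+\tfrac1{18}\,\tau\,\chi\,\phi .
\]
Since $\chi>0$ and $\phi\leq\tau\phi'$, this gives $\sin^2\vartheta\leq\frac23\tau\sin\vartheta+\frac1{18}\tau^2$. Hence
\begin{equation}\label{f:small}
\sin\vartheta\leq\Big(\frac13+\frac1{\sqrt6}\Big)\tau<\frac34\,\tau.
\end{equation}

On the other hand, \eqref{f:zeta} and \eqref{f:first} give $\phi'|\cos\vartheta|\leq1+\chi/3$. By \eqref{f:chi},
\[
|\cos\vartheta|\leq1-\tau^2+\frac{\tau^3}{3}\leq1-\frac23\,\tau^2,
\qquad\text{so that}\qquad
\sin^2\vartheta\geq1-|\cos\vartheta|\geq\frac23\,\tau^2.
\]
This contradicts \eqref{f:small}, because $\frac23>\frac9{16}$. \qed

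\section{Proof of Theorem \ref{t:R}}\label{secreg}

The estimate is obtained by trapping $u$ between two cones, and its optimality is shown by an explicit family of solutions.

\begin{proof}[Proof of {\rm (i)}]
We may assume that $u$ is nonconstant, so that $P>0$ by Theorem \ref{t:H}. After a translation and a scaling, let $y=0$, $u(0)=0$ and $\dist(0)=P(0)=1$. The letter $C$ denotes absolute constants.

Let $0<r\leq1/20$. By Lemma \ref{l:slope}(i) there are unit vectors $a_r,b_r$ with
\[
u(ra_r)\geq r,\qquad u(-rb_r)\leq-r.
\]
Let $|h|\leq r^2$, and let $e$ be a unit vector. We have $P(h)\leq1+Cr^2$ by \eqref{f:harnack}. Moreover $B_{6/7}(h)\subset\Omega$, $|re-h|\leq r+r^2<1/14$, and
\[
|re-h|\leq r-\pscal{e}{h}+\frac{|h|^2}{2r}.
\]
We apply Proposition \ref{p:chord} at the point $h$ with $\rho=1/7$. Since $\artanh\tau\leq\tau+\tau^3$ on $[0,1/2]$, we obtain
\[
|u(re)-u(h)|\leq r-\pscal{e}{h}+Cr^3.
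\]
The choices $e=a_r$ and $e=-b_r$ give
\[
\pscal{a_r}{h}-Cr^3\leq u(h)\leq\pscal{b_r}{h}+Cr^3\qquad\text{for all }|h|\leq r^2.
\]
It follows that $|a_r-b_r|\leq Cr$, and then that
\begin{equation}\label{f:affine}
|u(h)-\pscal{a_r}{h}|\leq Cr^3\qquad\text{for all }|h|\leq r^2.
\end{equation}

Comparing \eqref{f:affine} for $r$ and $r/2$, we get $|a_r-a_{r/2}|\leq Cr$. So the sequence $(a_{r/2^j})_j$ converges to a vector within $Cr$ of $a_r$, and by \eqref{f:affine} this vector is $\nabla u(0)$. Taking $r=|h|^{1/2}$ and undoing the normalization, we have proved that, for every $y\in\Omega$,
\begin{equation}\label{f:taylor}
|u(y+h)-u(y)-\pscal{\nabla u(y)}{h}|\leq C\,P(y)\,\frac{|h|^{3/2}}{\dist(y)^{1/2}}\qquad\text{if }|h|\leq\frac{\dist(y)}{400}.
\end{equation}

We return to the normalized setting, and let $|x|\leq10^{-3}$ and $|h|=|x|$. We use \eqref{f:taylor} at $0$ with the increments $x+h$ and $x$, and at $x$ with the increment $h$. Since $P(x)\leq C$ by \eqref{f:harnack}, this gives
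\[
|\pscal{\nabla u(x)-\nabla u(0)}{h}|\leq C|x|^{3/2}.
\]
The direction of $h$ is arbitrary, so $|\nabla u(x)-\nabla u(0)|\leq C|x|^{1/2}$.
\end{proof}

\begin{proof}[Proof of {\rm (ii)}]
It is enough to treat $n=2$, since dummy variables can be added. We identify $\R^2$ with $\mathbb C$. The examples come from the link between the planar equation and the heat equation in hodograph variables, which is due to Aronsson (see \cite{Ar68, Br}). We verify them directly.

For an integer $k\geq1$ and $(t,\theta)\in\R^2$, put
\[
F:=e^{k\theta+k^2t},\qquad z:=e^{t+i\theta}\Big(1+\frac Fk+iF\Big),\qquad U:=\theta+\Big(1+\frac1{k^2}\Big)F.
\]
Write $\log(1+F/k+iF)=\lambda_k(F)+i\beta_k(F)$, where
\[
\lambda_k(F)=\frac12\log\Big(\Big(1+\frac Fk\Big)^2+F^2\Big),\qquad\beta_k(F)=\arctan\frac{F}{1+F/k}.
\]
Both functions are positive, with positive derivative, for $F>0$. Then $z=re^{i\varphi}$, with
\begin{equation}\label{f:polar}
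\log r=t+\lambda_k(F),\qquad\varphi=\theta+\beta_k(F),
\end{equation}
and consequently
\begin{equation}\label{f:F}
\log r+\frac\varphi k=\frac{\log F}{k^2}+\lambda_k(F)+\frac{\beta_k(F)}{k}.
\end{equation}
As a function of $F$, the right-hand side of \eqref{f:F} is an analytic diffeomorphism of $(0,+\infty)$ onto $\R$. So \eqref{f:F} and \eqref{f:polar} determine $F$, $t$ and $\theta$ as analytic functions of $(\log r,\varphi)\in\R^2$. Restricting to $|\varphi|<\pi/2$, we obtain a real analytic function $u_k(z):=U$ on the right half-plane.

A direct computation gives
\[
\partial_\theta z=i\,e^{t+i\theta}\Big[1+\Big(k+\frac1k\Big)F\Big],\qquad
\partial_tz=e^{t+i\theta}\Big[1+\Big(k+\frac1k\Big)F+i(1+k^2)F\Big].
\]
These two vectors are linearly independent. Their scalar products with $i\,e^{-t+i\theta}$ are $1+(k+1/k)F=\partial_\theta U$ and $(1+k^2)F=\partial_tU$. Hence
\[
\nabla u_k=i\,e^{-t+i\theta}.
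\]
Thus $\partial_\theta z$ is parallel to $\nabla u_k$, and $|\nabla u_k|=e^{-t}$ does not depend on $\theta$. This means that $\Dinf u_k=0$.

Consider the disk $B:=\{|z-1|<1/2\}$. There $\lambda_k(F)$ is bounded uniformly in $k$: this is clear where $F\leq1$, and it follows from \eqref{f:F} where $F\geq1$. Hence $F$ and $|\nabla u_k|=e^{\lambda_k(F)}/r$ are uniformly bounded in $B$.

Finally, fix a real point $z=r\in[1,5/4)$, and let $F_\infty$ be a limit point of $F$ as $k\to\infty$. By \eqref{f:F}, either $F_\infty>0$ and $\log r=\frac12\log(1+F_\infty^2)$, or $F_\infty=0$ and $\log r\leq0$. In both cases $F_\infty=\sqrt{r^2-1}$. By \eqref{f:polar}, $t\to0$ and $\theta\to-\arctan\sqrt{r^2-1}$. Therefore
\[
\lim_{k\to\infty}|\nabla u_k(r)-\nabla u_k(1)|=2\sin\Big(\frac12\arctan\sqrt{r^2-1}\Big).
\]
The right-hand side is asymptotic to $\sqrt{2(r-1)}$ as $r\to1^+$. So, for every $\alpha>1/2$, the $C^{0,\alpha}$ seminorm of $\nabla u_k$ on $\{|z-1|<1/4\}$ tends to $+\infty$.
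\end{proof}

\end{document}
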